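\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Abel-Jacobi classes, spherical sheaves and Lagrangian subvarieties of the Calabi-Yau integrable system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\op}[1]{\operatorname{#1}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\Per}{\op{Per}}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{prp}{Proposition}
\newtheorem{que}{Question}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Abel-Jacobi classes on $3$-dimensional Calabi-Yau varieties}

Let $X$ be a Calabi-Yau threefold, by which we mean a smooth complex projective threefold with $K_X\simeq\O_X$ and $H^1(X,\O_X)=0$. An algebraic $1$-cycle $\xi$ on $X$ has a class $[\xi]_D$ in Deligne cohomology, which is an extension of integral cohomology by the intermediate Jacobian:
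$$0\to J(X)\to H^4_D(X)\to H^4(X,\Z)\to 0\,.$$
For a coherent sheaf $F$ we put $c_D(F):=[c_2(F)]_D$. The classes of algebraically trivial cycles form an abelian subvariety $J^{alg}(X)\subset J(X)$, and the classes of all cycles fill countably many of its cosets.

Now let $X$ vary in a {\it complete family}, i.e. a smooth projective family over a smooth connected quasi-projective base with bijective Kodaira-Spencer maps. Denote by $\M$ the space of pairs $t=(X_t,\Omega_t)$, where $X_t$ is a member of the family and $\Omega_t$ is a holomorphic volume form. Then $T_t\M=F^2H^3(X_t)$, and we set
$$n:=\dim\M=h^{2,1}(X)+1\,.$$
The groups $H^4_D(X_t)$ are the fibers of a complex manifold $\D\to\M$ of dimension $2n$. Donagi and Markman (\cite{DonM}, Theorems 3--5) proved the following:
\begin{itemize}
\item $\D$ has a canonical holomorphic symplectic form. The fibers are Lagrangian, and the form identifies the Lie algebra of $J(X_t)$ with $T^*_t\M$.
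\item The image in $\D$ of any family of $1$-cycles is isotropic.
\end{itemize}

We are interested in the locus of all cycle classes
$$\LL:=\{\,[\xi]_D\,|\,\,t\in\M,\ \xi\in CH^2(X_t)\}\subset\D\,.$$
Every cycle is a difference of two curves. Hence $\LL$ is a countable union of irreducible closed analytic subsets $\LL_\alpha$, the images of the irreducible components of the relative Hilbert scheme of pairs of curves. Each $\LL_\alpha$ is proper over $\M$ and isotropic, so $\dim\LL_\alpha\le n$. Those of dimension $n$ will be called the {\it Lagrangian components} of $\LL$.

Kontsevich and Soibelman proposed that $\LL$ is the natural index set for Donaldson-Thomas invariants (\cite{KoSo1}, Section 7.2, see also \cite{KoSo2}, Section 7.1). For derived categories of Calabi-Yau threefolds their picture consists of three assertions:

a) $\LL$ is the union of its Lagrangian components;

b) every such component is either finite over $\M$, or fibered in abelian varieties over a smaller subvariety of $\M$;

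c) numerical DT-invariants are integer weights on the components of the first type. Their Question 2 asks for natural weights on the other components.

By isotropy, a) is an existence statement: every class must move in a family of the largest possible dimension. This is clear for a cycle which deforms over all of $\M$. The problem lies in the cycles which one finds on special fibers, and in the continuous part $J^{alg}$. Relative moduli spaces of curves and sheaves have dimension at least $n$. In suitable situations they are critical loci of a potential whose derivative along $\M$ is the Abel-Jacobi class (see Clemens \cite{Cl1}, and \cite{Cl2} for the relation with obstructions). But the map to $\D$ can contract them, so this gives no lower bound for $\dim\LL_\alpha$. We know of no earlier general result in the direction of a).

\subsection{Lagrangian property}

Our main result is that a) holds for all Calabi-Yau threefolds, with integer coefficients, and that b) holds generically.

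\begin{thm}\label{main}
For every complete family of Calabi-Yau threefolds, each point of $\LL$ lies on a Lagrangian component. If the image of a Lagrangian component in $\M$ has codimension $c$, then its fiber over a general point $t$ of this image is a finite union of translates of a $c$-dimensional abelian subvariety of $J^{alg}(X_t)$.
\end{thm}

In particular, the Deligne class of any cycle on $X$ extends, as a multivalued class of algebraic cycles, over a subvariety of $\M$ of codimension at most $\dim J^{alg}(X)$.

There is an obvious candidate for the Lagrangian through a general point of $J^{alg}(X)$: one deforms this abelian variety over its Hodge locus. The Hodge conjecture predicts that the result consists of cycle classes. However, the candidate can have the wrong dimension. For the same reason b) is false as it stands.

\begin{thm}\label{example}
Let $X$ be the crepant resolution, described in Section 6, of the hypersurface
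$$x_1^6+x_1x_2^5+x_3^3+x_3x_4^5+x_5^5=0\quad\mbox{in}\quad{\bf P}(5,5,10,4,6)\,.$$
Then every Lagrangian component through a very general point of $J^{alg}(X)$ contains $J^{alg}(X)$, while its general fiber over its image in $\M$ has dimension strictly less than $\dim J^{alg}(X)$.
\end{thm}

Thus the Lagrangians of Theorem \ref{main} are not always the ones suggested by Hodge theory. Assertion c) and Question 2 of \cite{KoSo1} are much easier. We treat them in Section 5, for moduli spaces without strictly semistable sheaves, by pushing forward the virtual fundamental class.

\subsection{Sheaves which are isolated in their Abel-Jacobi fiber}

Theorem \ref{main} will be deduced from a statement about a single threefold. Fix a very ample line bundle $\O(1)$ on $X$ with first Chern class $h$. Stability of sheaves means Gieseker-Simpson stability with respect to $\O(1)$ (see \cite{Si}). A simple sheaf $G$ is {\it spherical} if $\Ext^1(G,G)=0$. Such a sheaf extends uniquely to all nearby fibers.

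\begin{thm}\label{key}
For every $\xi\in CH^2(X)$ there exist a stable sheaf $E'$, stable spherical sheaves $G_1,\dots,G_k$ and an integer $e$ such that
$$c_D(E')=[\xi+e\,h^2]_D+c_D(G_1)+\dots+c_D(G_k)\,,$$
and $E'$ is an isolated point of its fiber under the map $c_D$ on the moduli space of stable sheaves on $X$.
\end{thm}

Here is the idea. We represent $\xi$ by a sheaf $E$, whose deformations are the critical points of a potential $W(x)$. Suppose that $G$ is spherical and that $\Ext^1(E,G)$ and $\Ext^1(G,E)$ are lines, with coordinates $a$ and $b$. Then the potential of $E\oplus G$ has the form
$$W(x)+ab\,s(x)+O\big((ab)^2\big)\,.$$
Near a non-trivial extension the product $ab$ acts as a Lagrange multiplier and imposes the equation $s(x)=0$. So the moduli space loses one dimension, whereas its virtual dimension is still zero. Repeating this, we cut the fiber of $c_D$ down to a point.

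The difficulty is to find $G$. There are only countably many spherical sheaves, so no general position argument applies to them. We take line bundles on isolated Noether-Lefschetz surfaces. Then $s$ is essentially a Riemann theta function, and we prove that the restrictions of these line bundles to curves are dense in the Jacobians. This density replaces general position.

\subsection{Some analogies and questions}

1) The use of isolated Noether-Lefschetz surfaces as a source of cycles on Calabi-Yau threefolds is due to Voisin (\cite{Vo1}, \cite{Vo2}, \cite{Vo3}), who built on a density argument of Green. Her existence theorem is an essential input here. The torus-invariant potential of a direct sum is the one which underlies the wall-crossing formulas of \cite{KoSo1} and \cite{JS}.

2) Changing a deformation problem by attaching auxiliary objects is reminiscent of the combs of \cite{GHS}, although we remove deformations rather than create them. The functions of Section 2.3 are Betti coordinates of normal functions (cf. \cite{ACZ}), and the rescaling in Section 3.2 is of Brody-Zalcman type.

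3) The picture of \cite{KoSo1} was formulated for arbitrary smooth and compact $3d$ Calabi-Yau categories. We prove it only for threefolds. Our construction of spherical objects is geometric, and we have no substitute for it in a general category. We also leave open the following.

\begin{que}
Suppose that the Hodge locus of $J^{alg}(X)$ has codimension equal to $\dim J^{alg}(X)$. Is the resulting Lagrangian contained in $\LL$?
\end{que}

\subsection{About the content of the paper}

Section 2 concerns line bundles on ample surfaces in $X$ and their restrictions to curves. In Section 3 we construct the spherical sheaves. Theorems \ref{key} and \ref{main} are proved in Section 4. Section 5 deals with Donaldson-Thomas weights, and Section 6 contains the proof of Theorem \ref{example}.

The map $c_D$ is holomorphic on any smooth base of a family. Passing to a resolution, one sees that on an arbitrary reduced base it is continuous and has a closed analytic graph. This is all that we use about it.

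\section{Line bundles on surfaces}

\subsection{Surface sheaves}

We write $i$ for the embedding of any surface into $X$.

\begin{lmm}\label{represent}
For every $\xi\in CH^2(X)$ there exist arbitrarily large $l$, a smooth surface $S\in|\O(l)|$ and a line bundle $L$ on $S$ such that $c_2(i_*L)-\xi\in\Z\,h^2$.
\end{lmm}

{\it Proof.} Write $\xi=\sum n_jC_j$. The class $-\sum n_j[\O_{C_j}]\in K_0(X)$ has $c_1=0$ and $c_2=\xi$. In a resolution of $\O_{C_j}$ by sums of the sheaves $\O(m)$, the third and the fourth syzygies are locally free. So our class equals $[B]$ for some vector bundle $B$, modulo the span of the $[\O(m)]$. It follows that $c_1(B)\in\Z h$ and $c_2(B)-\xi\in\Z h^2$.

For $m\gg0$ take a general map $\O^{\op{rk}B}\to B(m)$. The locus of corank at least two has expected codimension $4$, hence is empty. The cokernel is therefore a line bundle on a smooth surface in $|\det B(m)|$, and its second Chern class is $c_2(B(m))$. $\blacksquare$

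From now on $H=\O(l)$, where $l\geqslant3$ is large enough for the theorem of Voisin quoted in Section 2.2.

\begin{defn}
A surface sheaf is a sheaf $i_*L$, where $L$ is a line bundle on a smooth member $S\in|H|$. Its degree is the intersection number $L\cdot H$ on $S$.
\end{defn}

Surface sheaves are stable, and they form an open subset of the moduli space of stable sheaves. We have $H^1(S,\O_S)=0$ and $K_S=H_{|S}$. For $\lambda\in H^1(S,\Omega^1_S)$, contraction with the Kodaira-Spencer classes gives a map
$$\mu_\lambda:H^0(S,H)\to H^2(S,\O_S)$$
between spaces of the same dimension. A first order deformation of $i_*L$ is the same as a first order deformation of $S$ in $X$ to which $L$ extends. Hence
\begin{equation}\label{rigid}
\Ext^1(i_*L,i_*L)=\op{Ker}\mu_{c_1(L)}\,.
\end{equation}

Let $i_*L_1,i_*L_2$ be surface sheaves whose supports meet transversally along a curve $\Gamma$. The derived dual of $i_*L_1$ is $i_*(L_1^{-1}\otimes H)[-1]$, and therefore
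\begin{equation}\label{ext}
\R\op{Hom}(i_*L_1,i_*L_2)=\R\Gamma(\Gamma,L_2\otimes L_1^{-1}\otimes H)[-1]\,.
\end{equation}
The genus $g$ of $\Gamma$ satisfies $g-1=H^3$. If the two sheaves have the same degree, the line bundle in (\ref{ext}) has degree $g-1$. In this case the determinant of the complex (\ref{ext}) is, in families, a local equation of the theta divisor $\Theta\subset Pic^{g-1}(\Gamma)$.

\subsection{Noether-Lefschetz cones}

For smooth $S\in|H|$ let $V:=\op{Ker}(H^2(S,\R)\to H^4(X,\R))$ be the vanishing cohomology. We identify these spaces for nearby surfaces. Denote by ${\cal V}^{1,1}$ the real analytic vector bundle whose points are the pairs $(S,\lambda)$ with $\lambda\in V$ of type $(1,1)$ on $S$.

We use the following theorem of Voisin (\cite{Vo3}, Proposition 2): {\it if $l$ is large enough and $S\in|H|$ is general, then $\mu_\lambda$ is surjective for some $\lambda\in H^1(S,\Omega^1_S)$.} Its standard consequence is the next lemma (cf. \cite{Vo3}, Section 1).

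\begin{lmm}\label{cone}
Let $U\subset|H|$ be any ball consisting of smooth surfaces. There exist a connected open cone $\KK\subset V$ and a real analytic map $\lambda\mapsto S(\lambda)$ from $\KK$ to $U$, homogeneous of degree zero, such that $\lambda\mapsto(S(\lambda),\lambda)$ is an open embedding $\KK\hookrightarrow{\cal V}^{1,1}$ and $\mu_\lambda$ is bijective on $S(\lambda)$.
\end{lmm}

{\it Proof.} The map $\mu_\lambda$ is linear in $\lambda$ and vanishes for classes restricted from $X$. So for general $S\in U$ the polynomial $\det\mu_\lambda$ is non-zero at some real vanishing class $\lambda$ of type $(1,1)$. Consider the projection ${\cal V}^{1,1}\to V$ near $(S,\lambda)$. Its differential is the identity on the fiber, and it induces $\pm\mu_\lambda$ on the quotients by the fiber. Hence the projection is a local isomorphism. It commutes with dilations, and we take its local inverse. $\blacksquare$

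\subsection{Relative periods}

Let $D_0,\dots,D_m$ be distinct smooth members of $|H|$. For a smooth $S\in|H|$ transversal to each of them, put $\Gamma_j=S\cap D_j$ and let $\Gamma$ be the disjoint union of these curves. We denote by $H_2(S,\Gamma)$ the homology of the mapping cone of $\Gamma\to S$, with real coefficients unless stated otherwise. These groups form a local system. The boundary map $\partial:H_2(S,\Gamma)\to H_1(\Gamma)$ is onto because $b_1(S)=0$.

Let $(S,\lambda)\in{\cal V}^{1,1}$, and represent $\lambda$ by a real closed $(1,1)$-form $\omega$. Since $\lambda\cdot H=0$, we can write $\omega_{|\Gamma}=dd^c\varphi$. For $\sigma\in H_2(S,\Gamma)$ set
$$\Per(\lambda,\sigma):=\int_\sigma\omega-\int_{\partial\sigma}d^c\varphi\,.$$
This is the value on $\sigma$ of the unique real lift of $\lambda$ to $F^1H^2(S,\Gamma;\C)$. It is therefore independent of the choices and linear in $\lambda$, and it depends real analytically on $(S,\lambda)$ and on the $D_j$. Suppose that $\lambda=c_1(L)$ and $\sigma$ is integral. Then $\Per(\lambda,\sigma)\in\R/\Z$ is the holonomy along $\partial\sigma$ of the flat unitary connection on $L_{|\Gamma}$. (We identify $U(1)$ with $\R/\Z$, choosing the sign accordingly.)

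\begin{lmm}\label{nonlinear}
Let $\sigma$ be a local flat section of $H_2(S,\Gamma)$. If $\Per(\lambda,\sigma)$ vanishes on a non-empty open subset of ${\cal V}^{1,1}$, then $\partial\sigma=0$.
\end{lmm}

{\it Proof.} By analytic continuation, such $\sigma$ form a monodromy invariant subspace $\Phi\subset H_2(S,\Gamma)$.

Fix $j$ and a point $q\in D_j$ which does not lie on the other surfaces. Take a general member of $|H|$ singular at $q$. By Bertini's theorem it is smooth and transversal to $D_0,\dots,D_m$ away from $q$. In suitable coordinates at $q$ it has the equation $z_1^2+z_2^2+z_3^2=0$, with $D_j=\{z_3=0\}$. This is the boundary singularity $B_2$ of \cite{Ar}. Since $H$ separates $1$-jets, the linear system gives a versal deformation of it. So $|H|$ contains a two-parameter family which near $q$ has the form
$$z_1^2+z_2^2+(z_3-s)^2=t\,.$$

Take as the base point $s=0$ and a small $t>0$. The real points form a sphere $\varepsilon$. The vanishing circle $\delta\subset\Gamma_j$ cuts it into two hemispheres $\tau_+,\tau_-$, which we orient so that $\partial\tau_\pm=\delta$ and $\varepsilon=\tau_+-\tau_-$. The class $\varepsilon$ lies in $V$, and $\varepsilon^2=-2$. By Lemma \ref{cone} it is not orthogonal to all nearby real $(1,1)$-classes. Hence $\varepsilon\notin\Phi$.

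For $s=\pm\sqrt t$ the surface is simply tangent to $D_j$, and one of the two hemispheres shrinks to a point. By the Picard-Lefschetz formula, the two monodromies in the $s$-plane are
\begin{equation}\label{PL}
\sigma\mapsto\sigma\pm\langle\partial\sigma,\delta\rangle\,\tau_+\,,\qquad
\sigma\mapsto\sigma\pm\langle\partial\sigma,\delta\rangle\,\tau_-\,.
\end{equation}
If $\langle\partial\sigma,\delta\rangle\ne0$ for some $\sigma\in\Phi$, then $\Phi$ contains both hemispheres and hence $\varepsilon$, which is impossible. Thus $\partial\Phi$ is orthogonal to $\delta$, and consequently to all its monodromy translates.

The restriction $H^0(X,H)\to H^0(D_j,H)$ is onto. So these translates are, up to sign, all the vanishing cycles of a very ample linear system on $D_j$. They span $H_1(\Gamma_j)$, because $b_1(D_j)=0$. Since $j$ was arbitrary, $\partial\Phi=0$. $\blacksquare$

Next we let the second surface move.

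\begin{lmm}\label{moving}
Let $D_x$, $x\in\Delta$, be a non-constant holomorphic family of smooth members of $|H|$ over a disc. Consider the space of triples $(S,\lambda,x)$ such that $(S,\lambda)\in{\cal V}^{1,1}$ and $S$ is transversal to $D_x$. It has no non-empty open subset on which all the functions $\Per(\lambda,\sigma)$, $\sigma\in H_2(S,S\cap D_x)$, are independent of $x$.
\end{lmm}

{\it Proof.} The space of triples is connected. So in the contrary case the derivatives of these functions in $x$ vanish everywhere.

Choose $x_1,x_2\in\Delta$ and a point $q\in D_{x_1}\setminus D_{x_2}$. Let $S_1\in|H|$ be general among the surfaces tangent to $D_{x_1}$ at $q$. Then $S_1$ is smooth, the curve $S_1\cap D_{x_1}$ has a single node, and $S_1$ is transversal to $D_{x_2}$. It follows that $S_1$ is transversal to $D_x$ for all $x$ outside a discrete set.

The monodromy along a small circle around $x_1$ is a positive power of a transformation (\ref{PL}), with some vanishing cycle $\delta$ and some thimble $\tau$ such that $\partial\tau=\delta$. The same is true for all $S$ close to $S_1$. We have $\delta\ne0$, since the vanishing cycles are conjugate and span $H_1(S\cap D_x)\ne0$. The functional $\Per(\lambda,\bullet)$ is invariant under this monodromy, and $\partial$ is onto. Hence $\Per(\lambda,\tau)=0$ for all $(S,\lambda)$ with $S$ close to $S_1$. Fixing $x$ on the circle, we get a contradiction with Lemma \ref{nonlinear}. $\blacksquare$

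\section{Spherical sheaves and theta divisors}

\subsection{Two lemmas on tori}

\begin{lmm}\label{dense}
Let $V$ be a Euclidean space with a lattice $V_\Z$, and $\KK\subset V$ a connected open cone. Let $\beta:\KK\to\R^r$ be real analytic and homogeneous of degree one. Assume that for $\zeta\in\Z^r\setminus\{0\}$ the function $\zeta\cdot\beta$ is never linear.

Then there is a unit vector $\lambda_*\in\KK$ with the following property. For any $\lambda_0\in V$, any integer $d\geqslant1$ and any $w\in(\R/\Z)^r$ there is a sequence $\lambda_\nu\in\KK\cap(\lambda_0+dV_\Z)$ such that
$$|\lambda_\nu|\to\infty\,,\qquad\lambda_\nu/|\lambda_\nu|\to\lambda_*\,,\qquad\beta(\lambda_\nu)\to w\ \op{mod}\ \Z^r\,.$$
\end{lmm}

{\it Proof.} For $\zeta\ne0$ the differential of $\zeta\cdot\beta$ is a non-constant analytic map $\KK\to V^*$, homogeneous of degree zero. By Baire's theorem there is a unit vector $\lambda_*$ at which none of these differentials is a rational linear form. Then no non-trivial character of $(\R/\Z)^r$ kills the subgroup $\beta'(\lambda_*)(dV_\Z)$, so this subgroup is dense.

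The set of attainable $w$ is closed, and it is non-empty by compactness of the torus. For fixed $v\in dV_\Z$ homogeneity gives
$$\beta(\lambda_\nu+v)-\beta(\lambda_\nu)\to\beta'(\lambda_*)(v)\,.$$
Thus the set is invariant under a dense subgroup, and is the whole torus. $\blacksquare$

\begin{lmm}\label{line}
Let $\Gamma$ be a smooth curve of genus $g\geqslant2$, and $v\ne0$ a constant vector field on $Pic^{g-1}(\Gamma)$. For $z$ in an open dense subset of $Pic^{g-1}(\Gamma)$, the line $u\mapsto z+uv$, $u\in\C$, meets $\Theta$ transversally at some smooth point.
\end{lmm}

{\it Proof.} The condition is open. The divisor $\Theta$ is reduced, irreducible and ample, so it is not invariant under the flow of $v$. Hence the set $\Sigma\subset\Theta$ where the derivative along $v$ of a local equation vanishes has dimension at most $g-2$. Therefore $\Sigma+\C v$ has measure zero, and it remains to show that every line meets $\Theta$.

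Suppose that some line does not. Let $\|\vartheta\|$ be the norm of the theta function in a metric with translation invariant curvature. Then $\log\|\vartheta(z+uv)\|=\phi(u)-\kappa|u|^2$, where $\phi$ is harmonic on $\C$ and $\kappa>0$. The left hand side is bounded above, so $\phi$ is the real part of a polynomial of degree at most two. Along some real ray the quadratic part of $\phi$ is non-positive, and along this ray $\|\vartheta\|\to0$. But a linear flow on a compact torus returns arbitrarily close to its initial point, where $\|\vartheta\|>0$. $\blacksquare$

\subsection{Construction of spherical sheaves}

We call two sheaves {\it orthogonal} if all $\Ext$-groups between them vanish. By Serre duality it is enough to check this in one direction.

\begin{prp}\label{gadget}
Let $E_x=i_*L_x$, $x\in\Delta$, be a non-constant holomorphic family of surface sheaves over a disc. Let $G_j=i_*L_j$, $1\le j\le m$, be surface sheaves of the same degree as $E_x$, with distinct supports. Then there exist a spherical surface sheaf $G$ of this degree and a point $x\in\Delta$ such that:

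1) the support of $G$ is transversal to the supports of $E_x,G_1,\dots,G_m$;

2) $G$ is orthogonal to $G_1,\dots,G_m$;

3) the determinant of the complex $\R\op{Hom}(E_\bullet,G)$ on $\Delta$ has a simple zero at $x$.

Moreover, $\chi(G)$ can be made smaller than any given number.
\end{prp}

{\it Proof.} Let $D_x$ and $D_j$ denote the supports. The family $D_x$ is non-constant, because the Picard groups of our surfaces are discrete. Shrink $\Delta$ so that $D_x$ is never one of the $D_j$, and so that there is a ball $U\subset|H|$ of smooth surfaces transversal to all $D_x$ and all $D_j$. Over $U\times\Delta$ we have the curves $\Gamma_0=S\cap D_x$ and $\Gamma_j=S\cap D_j$. We also write $L_0$ for $L_x$. Take a cone $\KK$ as in Lemma \ref{cone}.

{\it Step 1. The sheaves.}

For $S\in U$ choose a class $\gamma\in H^2(S,\Z)$ of the required degree, for example a parallel transport of $c_1(L_x)$. Choose a subgroup $V_\Z\subset H^2(S,\Z)$ which maps isomorphically onto a lattice in $V$. Since $H^2(S,\R)=V\oplus H^2(X,\R)$ and $H^2(X,\Z)=Pic(X)$, we can write
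$$d\,\gamma=\lambda_0+c_1(A)_{|S}\,,\qquad d\geqslant1,\quad\lambda_0\in V_\Z,\quad A\in Pic(X)\,.$$

Let $\lambda=\lambda_0+dv\in\KK$ with $v\in V_\Z$. On the surface $S(\lambda)$ the class $\gamma+v$ has type $(1,1)$. It is therefore the class of a line bundle $L_\lambda$, and $c_1(L_\lambda^d\otimes A^{-1})=\lambda$. The sheaf $G_\lambda:=i_*L_\lambda$ has the required degree and satisfies 1). It is spherical by (\ref{rigid}).

{\it Step 2. Their restrictions to curves.}

Let ${\cal P}\to U\times\Delta$ be the holomorphic family with fibers $\prod_{j=0}^mPic^{g-1}(\Gamma_j)$. In view of (\ref{ext}) we have to control the point
$$z(\lambda,x):=\big((L_\lambda\otimes L_j^{-1}\otimes H)_{|\Gamma_j}\big)_{0\le j\le m}\in{\cal P}\,.$$
Choose integral classes $\sigma_1,\dots,\sigma_r$, each in one of the groups $H_2(S,\Gamma_j;\Z)$, whose boundaries form a basis of $H_1(\Gamma;\R)$. To a point $(M_j)\in{\cal P}$ assign the holonomies along $\partial\sigma_1,\dots,\partial\sigma_r$ of the degree zero line bundles $(M_j\otimes L_j\otimes H^{-1})^d\otimes A^{-1}$. This defines a real analytic map
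$$\rho:{\cal P}\to(\R/\Z)^r\,,$$
which is an affine finite covering on every fiber. By construction $\rho(z(\lambda,x))=\beta(\lambda,x)$ modulo $\Z^r$, where
$$\beta:\KK\times\Delta\to\R^r\,,\qquad\beta(\lambda,x)=\big(\Per(\lambda,\sigma_1),\dots,\Per(\lambda,\sigma_r)\big)\,.$$
Here the periods are computed on $S(\lambda)$. The map $\beta$ is real analytic, and homogeneous of degree one in $\lambda$.

Periods over classes from $H_2(S)$ do not depend on $x$. So Lemma \ref{moving} shows that the partial differential $d_x\beta$ is not identically zero. Fix $x_*\in\Delta$ and shrink $\KK$ so that $d_x\beta\ne0$ on $\KK\times\{x_*\}$.

The map $\beta(\bullet,x_*)$ satisfies the hypothesis of Lemma \ref{dense}. Indeed, a linear function on $V$ has the form $\Per(\lambda,\sigma')$ with $\sigma'\in H_2(S)$. If it were equal to $\zeta\cdot\beta$, then Lemma \ref{nonlinear} applied to $\sum\zeta_i\sigma_i-\sigma'$ would give $\zeta=0$. Let $\lambda_*$ be the vector provided by Lemma \ref{dense}, and let ${\cal P}_*$ be the fiber over $(S(\lambda_*),x_*)$.

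{\it Step 3. Rescaling.}

Take any $w\in(\R/\Z)^r$ and a corresponding sequence $\lambda_\nu$. After passing to a subsequence, $z(\lambda_\nu,x_*)$ converges to a point $z=(z_0,\dots,z_m)\in{\cal P}_*$ with $\rho(z)=w$. By homogeneity,
$$\beta\big(\lambda_\nu,x_*+u/|\lambda_\nu|\big)-\beta(\lambda_\nu,x_*)\ \to\ d_x\beta(\lambda_*,x_*)(u)$$
uniformly for $u$ in compact subsets of $\C$. Hence the holomorphic maps
$$u\mapsto z\big(\lambda_\nu,x_*+u/|\lambda_\nu|\big)\in{\cal P}$$
converge locally uniformly to the map $u\mapsto(z_0+\ell(u),z_1,\dots,z_m)$. Here $\ell$ is a non-zero $\R$-linear map, determined by $d_x\beta(\lambda_*,x_*)$ and so independent of $w$. The limit is holomorphic, and therefore $\ell$ is $\C$-linear.

{\it Step 4. The choice of $w$.}

Call $z\in{\cal P}_*$ good if $z_j\notin\Theta$ for $j\geqslant1$ and the line $z_0+\ell(u)$ meets $\Theta$ transversally at a smooth point. By Lemma \ref{line} the good points form an open dense set. Since $\rho$ is a finite covering, we can choose $w$ all of whose preimages in ${\cal P}_*$ are good.

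Put $G=G_{\lambda_\nu}$ for large $\nu$. Property 2) follows from (\ref{ext}). Property 3) follows from (\ref{ext}) and Hurwitz's theorem, applied to a local equation of the relative theta divisor. Finally, $\lambda_*^2<0$ by the Hodge index theorem. By Riemann-Roch, $\chi(G_{\lambda_\nu})\to-\infty$. $\blacksquare$

\section{Cutting down moduli spaces}

\subsection{Limits of differentials of the potential}

Let $Z$ be a scheme of finite type over $\C$. By a {\it critical chart} at $x\in Z$ we mean an isomorphism of the analytic germ $(Z,x)$ with the critical scheme of a holomorphic germ $W:(\C^N,0)\to\C$.

The next lemma is a form of Thom's $a_W$-condition. The point is that the open set does not depend on the chart.

\begin{lmm}\label{thom}
Every non-empty reduced closed analytic subset of $Z$ has a non-empty open subset $Y$, which is a connected manifold, with the following property. Take any $x\in Y$, any critical chart at $x$, and any sequence $x_\nu\to0$ in $\C^N$ with $dW(x_\nu)\ne0$. Then every limit of the covectors $dW(x_\nu)/|dW(x_\nu)|$ vanishes on $T_xY$.
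\end{lmm}

{\it Proof.} Embed $Z$ locally into a smooth variety. Let $Z_j\subset Z$ be the images of the irreducible components of the normal cone. These finitely many subvarieties do not depend on the embedding (\cite{B}, Section 1.1). Their local branches are obtained in the same way from any analytic embedding, because enlarging an embedding only multiplies the cone by a vector space.

By Whitney's theorem \cite{Wh} we can choose $Y$ so that each $Z_j$ is either disjoint from $Y$, or contains $Y$ and satisfies condition (a) along it. The latter means that at $x\in Y$ all limits of tangent spaces to the smooth part of $Z_j$ contain $T_xY$. This condition is also independent of the embedding.

In a critical chart, the normal cone is embedded in $T^*\C^N$ as the limit of the graphs of $s\,dW$ for $s\to\infty$. It contains the limits in question. It is conic and Lagrangian (see \cite{HMS}, and \cite{B}, Theorem 4.9). Hence it is the union of the conormal varieties of the branches of the $Z_j$. By condition (a), its fiber over $x$ annihilates $T_xY$. $\blacksquare$

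\subsection{Proof of Theorem \ref{key}}

By Lemma \ref{represent} there is a surface sheaf whose class is $[\xi]_D$ modulo $\Z\,[h^2]_D$. Let $Z$ be the moduli scheme of surface sheaves with its Hilbert polynomial. Apply Lemma \ref{thom} to the reduced fiber of $c_D:Z\to H^4_D(X)$ through this sheaf. We get a manifold $Y$, open in the fiber. We may assume that it carries a universal family $E_x$. Put $k=\dim Y$. If $k=0$ there is nothing more to prove, so let $k\geqslant1$.

{\it Step 1. The spherical sheaves.}

We construct pairwise orthogonal spherical surface sheaves $G_1,\dots,G_k$ and locally closed submanifolds $Y=Y_0\supset Y_1\supset\dots\supset Y_k$ with $\dim Y_j=k-j$. Given $Y_{j-1}$, apply Proposition \ref{gadget} to a disc embedded in $Y_{j-1}$ and to $G_1,\dots,G_{j-1}$. We obtain $G_j$, and a point at which the function $\det\R\op{Hom}(E_\bullet,G_j)$ on $Y_{j-1}$ vanishes with non-zero differential. Let $Y_j$ be a small neighborhood of this point in the zero set.

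Let $E$ be the sheaf given by the point $Y_k$. A simple zero of the determinant forces one-dimensional cohomology. Together with Serre duality this gives
$$\dim\Ext^1(E,G_j)=\dim\Ext^2(E,G_j)=\dim\Ext^1(G_j,E)=1\,.$$
Let $e_j$ be a generator of $\Ext^1(E,G_j)$. Up to a non-zero factor, the differential of the $j$-th determinant at $E$ is the Yoneda product
$$\theta_j:T_EY\subset\Ext^1(E,E)\to\Ext^2(E,G_j)\,,\qquad w\mapsto e_j\circ w\,.$$
By construction $\theta_1,\dots,\theta_k$ are linearly independent.

Write $G_0:=E$, and let $\overline\chi$ be the mean of $\chi(G_0),\dots,\chi(G_k)$. At the last step we choose $\chi(G_k)$ so small that
\begin{equation}\label{mean}
\chi(G_j)>\overline\chi\qquad\mbox{for }0\le j<k\,.
\end{equation}

{\it Step 2. The stable sheaf.}

Form the extensions
$$0\to G_k\to E''\to E\to0\,,\qquad0\to E''\to E'\to\bigoplus_{0<j<k}G_j\to0\,.$$
The first is the non-split one. By orthogonality $\Ext^1(G_j,E'')=\Ext^1(G_j,E)$ for $0<j<k$, and we take the second extension with all components non-zero. The class $c_D(E')$ has the form stated in the Theorem.

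Let us check that $E'$ is stable. The sheaves $G_0,\dots,G_k$ have distinct supports, and their Hilbert polynomials $P_{G_j}$ differ only in the constant term. Let $B\subset E'$ be a non-zero proper subsheaf, and let $I$ be the set of $j$ such that $\op{Supp}G_j\subset\op{Supp}B$. The induced filtration shows that
$$P_B=\sum_{j\in I}P_{G_j}-P_Q\,,$$
where $Q$ is the sum of the cokernels on the graded pieces, and $\dim Q\le1$. If $\dim Q=1$ or $I=\{0,\dots,k\}$, then $B$ does not destabilize.

In the remaining case it suffices, by (\ref{mean}), to show that $k\in I$. Suppose that $k\notin I$. If $0\in I$, then the first extension splits over a subsheaf of $E$ of finite colength. If $0\notin I$, then the second one splits over a subsheaf of $\oplus_{j\in I}G_j$ of finite colength. Neither is possible: the sheaves $G_k$ and $E''$ have depth two, so $\Ext^1$ from a sheaf of finite length to either of them vanishes.

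{\it Step 3. The local model.}

Put $F=E\oplus G_1\oplus\dots\oplus G_k$. Its automorphism group is the torus $T=(\C^*)^{k+1}$. We use the theorem of Joyce and Song (\cite{JS}, Theorem 5.5), which in this case says the following. {\it There is a $T$-invariant holomorphic function $f$ on an invariant neighborhood of $0\in\Ext^1(F,F)$ such that $Crit(f)$ has tangent space $\Ext^1(F,F)$ at $0$ and carries a $T$-equivariant deformation of $F$, and the induced map from $[Crit(f)/T]$ to the stack of coherent sheaves is \'etale.}

Let $x,a_j,b_j$ be linear coordinates on $\Ext^1(E,E)$, $\Ext^1(E,G_j)$, $\Ext^1(G_j,E)$. There are no other summands in $\Ext^1(F,F)$. By invariance, $f$ is a function of $x$ and of the products $p_j=a_jb_j$:
$$f=W(x)+\sum_{j=1}^kp_j\,s_j(x)+O(|p|^2)\,.$$
It has no quadratic part, so $s_j(0)=0$. The $T$-fixed locus $Crit(W)$ parametrizes the deformations which preserve the direct sum decomposition. Since the $G_j$ are rigid, $W$ gives a critical chart for $Z$ at $E$. The point $(x,0,0)$ corresponds to $E_x\oplus G_1\oplus\dots\oplus G_k$.

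Let $w\in T_EY$. It is unobstructed, because $Y$ is smooth. We ask whether the tangent vector $w+e_j$ extends to second order. By deformation theory this happens exactly when its Yoneda square vanishes, i.e. when $\theta_j(w)=0$. By the equation $df=0$ it happens exactly when $ds_j(w)=0$. Thus $ds_j$ and $\theta_j$ have the same kernel on $T_EY$, and
\begin{equation}\label{basis}
ds_1,\dots,ds_k\ \mbox{ restrict to a basis of }\ T_E^*Y\,.
\end{equation}

{\it Step 4. The multipliers vanish.}

We claim that $p=0$ at all points of $Crit(f)$ near the origin. Otherwise there is a sequence of critical points tending to $0$ with $p\ne0$. We may assume that $p/|p|$ tends to a unit vector $(c_1,\dots,c_k)$. The equation $\partial f/\partial x=0$ gives
$$-\frac{dW(x)}{|p|}\ \to\ \sum_jc_j\,ds_j(0)\,.$$
By (\ref{basis}) the right hand side is non-zero on $T_EY$. This contradicts Lemma \ref{thom}.

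{\it Step 5. Conclusion.}

Consider a point $(x,a,b)\in Crit(f)$ close to $0$ whose sheaf is stable and has class $c_D(F)$. By Step 4 we have $a_jb_j=0$, and the equations of $Crit(f)$ become
$$dW(x)=0\,,\qquad a_js_j(x)=b_js_j(x)=0\,.$$
If $a_j=b_j=0$ for some $j$, the sheaf has non-scalar automorphisms. So for each $j$ exactly one of $a_j,b_j$ is non-zero, and $s_j(x)=0$.

The $T$-orbit of our point has $(x,0,0)$ in its closure. By continuity of $c_D$ we get $c_D(E_x)=c_D(E)$, and hence $x\in Y$. Now (\ref{basis}) forces $x=0$. Therefore such points lie in at most $2^k$ orbits of $T$.

The sheaf $E'$ degenerates to its associated graded sheaf $F$. So it occurs at points of $Crit(f)$ arbitrarily close to $0$. The stable sheaves parametrized by a small neighborhood of $0$ form an open subset of the moduli space. We have shown that this subset contains only finitely many sheaves with class $c_D(E')=c_D(F)$. The Theorem is proved. $\blacksquare$

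\subsection{Proof of Theorem \ref{main}}

Let $\xi$ be a cycle on $X=X_{t_0}$, and let $\O(1)$ be relatively very ample on the family. Take $E',G_1,\dots,G_k$ from Theorem \ref{key}. Let $M\to\M$ be the relative moduli space of stable sheaves.

The completed local ring of $M$ at $E'$ has a presentation over that of $\M$ with $\dim\Ext^1(E',E')$ generators and at most $\dim\Ext^2(E',E')$ relations. These numbers are equal by Serre duality. Hence every branch of $M$ at $E'$ has dimension at least $n$. The point $E'$ is isolated in its fiber under $c_D:M\to\D$. By the finite mapping theorem, the image of a branch is an irreducible analytic germ of dimension at least $n$, contained in $\LL$.

The map $M\to\M$ is \'etale at each $G_j$. Therefore $[e\,h^2]_D+\sum c_D(G_j)$ extends to a holomorphic section of $\D$ near $t_0$, with values in $\LL$. Subtracting this section, we get an irreducible germ of dimension at least $n$ which passes through $[\xi]_D$ and lies in $\LL$. By Baire's theorem it lies in a single $\LL_\alpha$. Since $\LL_\alpha$ is isotropic, it is Lagrangian.

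Now let $\Lambda$ be a Lagrangian component whose image $\M'\subset\M$ has codimension $c$. For general $t\in\M'$ the fiber $\Lambda_t$ has pure dimension $c$. At a general point of each of its components, $\Lambda$ is smooth and submersive over $\M'$. At such a point the Lagrangian condition says that the tangent space to $\Lambda_t$ is the conormal space of $\M'$ in $T_t^*\M=\op{Lie}J(X_t)$. So every component of $\Lambda_t$ is compact and parallel to one fixed subspace. It is thus a translate of a fixed subtorus. It lies in a countable union of cosets of $J^{alg}(X_t)$, hence in one of them. $\blacksquare$

\section{Donaldson-Thomas weights}

Fix a Hilbert polynomial $P$ for which all semistable sheaves on the fibers are stable. The relative moduli space $M=M_P$ is projective over $\M$. It has a relative perfect obstruction theory of virtual dimension zero (\cite{T}, \cite{HT}). This gives a virtual class $[M]^{vir}$ of dimension $n$, whose Gysin restriction to each fiber $M_t$ is $[M_t]^{vir}$ (see \cite{BF}).

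The image $c_D(M)\subset\LL$ is a closed analytic subset of dimension at most $n$. Its Borel-Moore homology in degree $2n$ is freely generated by its $n$-dimensional components. So the following definition makes sense.

\begin{defn}
The Donaldson-Thomas weights $\Omega_P(\Lambda)\in\Z$ of the Lagrangian components are the coefficients of the cycle
$$DT_P:=(c_D)_*[M]^{vir}=\sum_\Lambda\Omega_P(\Lambda)\,[\Lambda]\,.$$
\end{defn}

We denote by $\nu_{M_t}$ the Behrend function of $M_t$.

\begin{prp}
1) Let $t\in\M$ be arbitrary, and let $K$ be a connected component of $c_D(M_t)$. The intersection multiplicity of $DT_P$ with the fiber $H^4_D(X_t)$ along $K$ is the weighted Euler characteristic $\chi(c_D^{-1}(K),\nu_{M_t})$.

2) If $\Lambda$ dominates $\M$, then $\Omega_P(\Lambda)=\chi(c_D^{-1}(y),\nu_{M_t})$, where $y\in\Lambda$ is a general point and $t$ is its image.

3) If $\Lambda\subset c_D(M)$ and all components of $M$ which map onto $\Lambda$ have dimension $n$, then $\Omega_P(\Lambda)>0$.
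\end{prp}

{\it Proof.} Gysin restriction commutes with proper direct image. So the multiplicity in 1) is the degree of $[M_t]^{vir}$ on the open and closed subscheme $c_D^{-1}(K)$. By Behrend's theorem \cite{B} this is the weighted Euler characteristic. In 2), the set $c_D(M)$ near $y$ is either empty or equal to $\Lambda$, which is \'etale over $\M$ there, and we apply 1). For 3), note that the virtual class equals the fundamental class wherever $M$ has the expected dimension. $\blacksquare$

Part 2) shows that on dominant components we recover the numerical invariants of c). The other weights are the natural extension asked for in Question 2 of \cite{KoSo1}.

\section{An example with jumping fibers}

Here we prove Theorem \ref{example}. Let $y_1,\dots,y_5$ be the five monomials of the equation, in the order written there. Put $W=\sum y_i$ and $P=x_1x_2x_3x_4x_5$. Both have weighted degree $30$.

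For small $\psi$ the hypersurfaces $\overline X_\psi=\{W=\psi P\}$ form a smooth family of orbifolds with trivial canonical bundle. The local equivariant Hilbert schemes of \cite{BKR} give a simultaneous projective crepant resolution $X_\psi$. We take $X=X_0$ and $\overline X=\overline X_0$. Let $\Omega_\psi$ be the residue of $\omega/(W-\psi P)$, where $\omega$ is the standard $4$-form. We obtain a curve in $\M$ through the point $t_0=(X,\Omega_0)$.

Denote by $N\subset H^3(X,\Q)$ the space of classes which vanish on some non-empty Zariski open set. It is a Hodge substructure of type $(2,1)+(1,2)$, equal to $H_1(J^{alg}(X),\Q)$ (see \cite{Mu}).

\subsection{A Yukawa coupling}

Let $\Omega'$ and $\Omega''$ be the first two derivatives of the class $[\Omega_\psi]$ at $\psi=0$.

\begin{lmm}\label{yukawa}
The class $\Omega'$ is orthogonal to $N$. The class $\Omega''$ belongs to $N\otimes\C$, and does not belong to $F^2H^3(X)$.
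\end{lmm}

{\it Proof.} Let $\Pi$ be the group of diagonal matrices preserving $W$, and let $\chi=\det$. We have
$$P^{15}=y_1^2y_2^3y_3^4y_4^3y_5^3\,,$$
so $\chi$ has order $15$. The classes $\Omega_0,\Omega',\Omega''\in H^3(\overline X,\C)$ transform by $\chi,\chi^2,\chi^3$.

By \cite{St}, the space $\op{Gr}_F^{3-j}H^3(\overline X)$ is the part of degree $30j$ of the Jacobian ring, twisted by $\chi$. The $j$-th derivative of $\Omega_\psi$ corresponds to a non-zero multiple of $P^j$. The Jacobian ring is
$$\frac{\C[x_1,x_2]}{(6x_1^5+x_2^5,\ x_1x_2^4)}\otimes\frac{\C[x_3,x_4]}{(3x_3^2+x_4^5,\ x_3x_4^4)}\otimes\frac{\C[x_5]}{(x_5^4)}\,.$$
The monomials $x_1^2x_2^2$ and $x_5^2$ are non-zero for degree reasons. So is $x_3^2x_4^2$, since the only relation in its degree is $3x_3^2x_4^2+x_4^7=0$. Hence $P^2\ne0$ in this ring, and $\Omega''\notin F^2$.

The group $\Pi$ is a product of three groups acting on the three factors. In each factor the invariant monomials have degrees divisible by $30$. Those of degree $30$ are among the $y_i$, which vanish in the ring. The factors have top degrees $40,32,18$. So the only invariants are the constants, and the $\chi$-eigenspace of $H^3(\overline X,\C)$ is $\C\,\Omega_0$.

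The sum of the Galois conjugates of this eigenspace is defined over $\Q$. It gives a Hodge substructure $N'$, irreducible as a rational representation of $\Pi$. Since $2$ is prime to $15$, we have $\Omega'\in N'\otimes\C$. The largest Hodge substructure of $N'$ without $(3,0)$-part is $\Pi$-invariant and proper, hence zero. So the orthogonal projection $N\to N'$ vanishes, and $\Omega'\perp N$.

Finally, consider the open set $X^\circ=\{P\ne0,\ y_1+y_2\ne0\}$. Its quotient by $\Pi$ is $U_1\times U_2$, where
$$U_1=\{r=y_1/y_2\ne0,-1\}\,,\qquad U_2=\{y_3y_4y_5(y_3+y_4+y_5)\ne0\}\subset{\bf P}^2\,.$$
The quotient of $X^\circ$ by $\op{Ker}\chi^3$ is obtained from it by extracting a fifth root of
$$(P/y_5)^{15}=r^2\cdot(y_3/y_5)^4(y_4/y_5)^3\cdot(y_2/y_5)^5\,.$$
It is therefore finitely covered by a product $\widetilde U_1\times\widetilde U_2$. Here $\widetilde U_1$ is the affine rational curve with coordinate $r^{1/5}$, and $\widetilde U_2$ is a smooth affine surface. The group $H^3$ of this product equals $H^1(\widetilde U_1)\otimes H^2(\widetilde U_2)$, which has weights $\geqslant4$. Thus the $\chi^3$-eigenspace of $H^3(X^\circ,\C)$ has weights $\geqslant4$. The class $\Omega''$ has weight $3$, so it vanishes on $X^\circ$. $\blacksquare$

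\subsection{Proof of Theorem \ref{example}}

Put $A=J^{alg}(X)$. Only countably many $\LL_\alpha$ exist. Hence any of them which passes through a very general point of $A$ contains $A$. Let $\Lambda\supset A$ be a Lagrangian component, and let $c$ be the codimension of its image $\M'\subset\M$. The general fiber of $\Lambda$ has dimension $c$, and the fiber over $t_0$ has dimension $\dim A$. So $c\le\dim A$, and we have to exclude equality.

Suppose that $c=\dim A$. Let $\M''$ be a branch of $\M'$ at $t_0$. For a rational subspace $N''\subset H^3(X,\Q)$ of dimension $2c$, consider the set of $t\in\M''$ such that
\begin{itemize}
\item $N''$ is a Hodge substructure of $H^3(X_t)$ orthogonal to $\Omega_t$,
\item the fiber $\Lambda_t$ contains a translate of the corresponding subtorus.
\end{itemize}
This set is analytic, because $\Lambda$ is proper over $\M$. By Theorem \ref{main} and Baire's theorem, it is all of $\M''$ for some $N''$. Over $t_0$ the translate lies in a coset of $A$. Comparing dimensions, we get $N''=N$. Thus the periods
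$$\pi_\gamma(t)=\int_X\gamma\wedge\Omega_t\,,\qquad\gamma\in N\otimes\C\,,$$
vanish on $\M''$.

Their differentials at $t_0$ cut out the subspace $F^2\cap N^\perp\subset T_{t_0}\M$, of codimension $c$. It follows that $\M''$ is smooth at $t_0$ and has this tangent space. By Lemma \ref{yukawa} the tangent space contains $\Omega'$.

By the same Lemma there is a class $\gamma\in N\otimes\C$ of type $(2,1)$ with $\int\gamma\wedge\Omega''\ne0$. Since $F^2$ is isotropic, $d\pi_\gamma(t_0)=0$. So the Hessian of $\pi_\gamma$ at $t_0$ is well defined, and it vanishes on $T_{t_0}\M''$. But its value on $(\Omega',\Omega')$ is $\int\gamma\wedge\Omega''\ne0$. This contradiction proves the Theorem. $\blacksquare$

\begin{rmk}
The last two paragraphs show that the locus where $N$ stays orthogonal to $\Omega_t$ has codimension greater than $\dim A$ at $t_0$. So the deformations of $A$ over its Hodge locus sweep out a subvariety of $\D$ of dimension less than $n$. Nevertheless, by Theorem \ref{main}, the whole of $A$ lies on an $n$-dimensional family of cycle classes.
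\end{rmk}

\end{document}
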